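\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{question}{Question}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\fix}{\mathrm{Fix}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title[Common fixed points for commuting $C^1$ interval maps]{Common fixed points for commuting continuously differentiable interval maps}
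\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37E05, 54H25, 37C25, 39B12}
\keywords{Interval map, commuting maps, common fixed point, change of measure, window perturbation, Lebesgue measure preserving}

\begin{abstract}
We prove that every family of pairwise commuting $C^1$ maps of a compact interval has a common fixed point. Thus the common fixed point conjecture of the 1950s, which fails for continuous and even for Lipschitz maps, is true for continuously differentiable maps. For a finite family it suffices that the composition of its members is $C^1$. We also show that two commuting maps whose composition is $C^1$ and topologically mixing either have a common iterate or form a factor of a pair of folding maps. In both cases one change of coordinate makes both maps Lebesgue measure preserving.
\end{abstract}
\maketitle

\section{Introduction}

Throughout the paper $I:=[0,1]$, all maps are continuous, and two maps $f,g$ \emph{commute} if $f\circ g=g\circ f$. The study of commuting maps in dimension one goes back to Julia \cite{Ju} and Ritt \cite{Ri}, who in the early 1920s described the commuting pairs of polynomials. Their description implies that two commuting polynomials which map $I$ into itself have a common fixed point there. Between 1954 and 1956 Dyer, Shields and Dubins independently asked whether the same holds for all commuting maps of $I$, and in 1957 Isbell \cite{Is} published a version of the problem. A decade later Boyce \cite{Bo} and Huneke \cite{Hu} found counterexamples, and one of Huneke's pairs consists of Lipschitz maps. Accounts of this history can be found in \cite{Br,Mc}.

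It has remained a problem to decide which natural hypotheses restore the conclusion; see for instance the question in the introduction of \cite{AM}. Apart from polynomials, commuting maps $f,g$ of $I$ are known to have a common fixed point when
\begin{enumerate}[(a)]
\item both are open \cite{Co}, or just one of them is open \cite{Fo,Jo},
\item the iterates of one of them are equicontinuous, or one of them has no periodic points other than fixed points (see \cite{Ca,Mc}),
\item both are piecewise monotone and they commute strongly, which means that $f\circ g^{-1}=g^{-1}\circ f$ as set-valued maps \cite{AM}.
\end{enumerate}
Each of these conditions restricts the dynamics or the way the maps fold. In dimension two, on the other hand, there are positive results that rest on regularity. Shields \cite{Sh} obtained common fixed points for commuting maps of the closed disk which are holomorphic in its interior. Franks, Handel and Parwani \cite{FHP} obtained them for abelian groups of orientation preserving $C^1$ diffeomorphisms of the plane with a nonempty compact invariant set. The corresponding problem on the interval is the smooth case of the original conjecture.

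\begin{question}\label{q:A}
Do two commuting $C^1$ maps of the interval have a common fixed point?
\end{question}

The closest earlier result is from 1965. Schwartz \cite{Sc} proved that if $f$ is $C^1$ and $g$ commutes with $f$, then $f$ shares a fixed point with \emph{some iterate} of $g$. We know of no published result that removes the iterate, even when both maps are $C^\infty$. Our main theorem answers Question~\ref{q:A} for any number of maps, with no assumption on their critical sets.

\begin{thm}\label{t:main}
\mbox{}
\begin{enumerate}
\item Let $f_1,\dots,f_d\colon I\to I$ be pairwise commuting continuous maps such that $f_1\circ\dots\circ f_d$ is $C^1$. Then $f_1,\dots,f_d$ have a common fixed point.
\item Every family of pairwise commuting $C^1$ maps of $I$ has a common fixed point.
\end{enumerate}
\end{thm}

By Huneke's example, $C^1$ cannot be replaced by Lipschitz. The theorem also shows that no counterexample to the original conjecture can be made $C^1$ by a topological conjugacy.

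For polynomials the common fixed point comes from a classification, which suggests a second question.

\begin{question}\label{q:B}
Is there a counterpart of the theorem of Julia and Ritt for commuting $C^1$ interval maps?
\end{question}

For a positive integer $m$ let $T_m(x):=\dist(mx,2\Z)$, $x\in I$. We call $T_m$ and $1-T_m$ the \emph{folding maps} with $m$ laps. They are the piecewise affine models of the Chebyshev polynomials and their negatives. Under a mixing assumption we obtain the following answer.

\begin{thm}\label{t:ritt}
Let $f,g\colon I\to I$ be commuting continuous maps such that $f\circ g$ is $C^1$ and topologically mixing. Then at least one of the following holds:
\begin{enumerate}
\item $f^a=g^b$ for some integers $a,b\ge0$ which are not both zero,
\item there are commuting folding maps $\tau,\tau'$ and a continuous surjection $\psi\colon I\to I$ such that $f\circ\psi=\psi\circ\tau$ and $g\circ\psi=\psi\circ\tau'$.
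\end{enumerate}
In either case there is a homeomorphism of $I$ which conjugates both $f$ and $g$ to Lebesgue measure preserving maps.
\end{thm}

One step of our proof parallels an idea used by Bobok, \v Cin\v c, Oprocha and Troubetzkoy \cite[Theorem 2]{BCOT}. To obtain a map with prescribed metric behavior, they first build a suitable measure and then take its distribution function as the new coordinate. This suits commuting maps, because a change of coordinate preserves commutation while a perturbation usually destroys it. We make such a change on the unstable ray of a repelling fixed point. The measure is selected by covering relations between intervals, the tool which gives shadowing in \cite{BCOT}, and in the new coordinate the maps that preserve the ray become linear. If their slopes are multiplicatively independent, we show that every map of the family acts on a single function $\psi$ as a regular $m$-fold window perturbation in the sense of \cite{BCOT}. So the basic construction of that paper appears here as a normal form.

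Several other ingredients are classical. Linearizing commuting maps at a common repelling point is the method of Julia \cite{Ju} and Eremenko \cite{Er}. Baxter \cite{Ba} studied how $f$ and $g$ permute the fixed points of $f\circ g$, and Lemma~\ref{l:sources} is in the spirit of \cite{Ba,Sc}. Coordinates in which a single piecewise monotone map has constant absolute slope are due to Parry \cite{Pa} and to Milnor and Thurston \cite{MT}. The eigenvector argument in Lemma~\ref{l:measure} is of Krein--Rutman type. Lemma~\ref{l:circle} uses a theorem of Furstenberg \cite{Fu}, as well as the rescaling argument from its proof.

The paper is organized as follows. Section~\ref{sec:prelim} fixes the notation and states the results that we quote. In Section~\ref{sec:sources} we show that a minimal counterexample has a repelling point with finite orbit and dense unstable set. In Section~\ref{sec:measure} we construct the measure and derive the normal form. Both theorems are proved in Section~\ref{sec:proofs}.

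\section{Preliminaries}\label{sec:prelim}

Let $\N:=\{1,2,\dots\}$ and $\N_0:=\N\cup\{0\}$, and let $\lambda$ be the Lebesgue measure on $I$. We often write $fg$ for $f\circ g$. By an \emph{interval} we mean a nonempty compact interval, possibly a point. A set $J$ is \emph{invariant} under $f$ if $f(J)\subset J$. For intervals $J_n\subset I$ we write $J_n\to I$ if $\min J_n\to0$ and $\max J_n\to1$. An interval map $f$ is topologically mixing exactly when $f^n(J)\to I$ for every nondegenerate interval $J$. The variation of $f$ on $J$ is denoted by $\Var(f|J)$, and the set of fixed points of $f$ by $\fix(f)$. Derivatives at $0$ and $1$ are one-sided.

Given commuting maps $f_1,\dots,f_d$ and $\ba=(a_1,\dots,a_d)\in\N_0^d$, put $f^{\ba}:=f_1^{a_1}\cdots f_d^{a_d}$ and $S:=\{f^{\ba}:\ba\in\N_0^d\}$. Our standing hypothesis on these maps in Sections~\ref{sec:sources} and~\ref{sec:measure} is the following.
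\begin{itemize}
\item[(H)] The maps $f_1,\dots,f_d$ are pairwise commuting surjections of $I$, and $h:=f^{\be}$ is $C^1$ for a fixed $\be\in\N^d$.
\end{itemize}
Since all entries of $\be$ are positive,
\begin{equation}\label{e:divide}
\text{for each } s\in S \text{ there are } s^*\in S \text{ and } k\in\N \text{ with } s^*s=ss^*=h^k.
\end{equation}

We say that a function $\Psi$ \emph{has period $t>0$ on $V\subset\R$} if $\Psi(u+t)=\Psi(u)$ whenever $u,u+t\in V$. We will need four elementary facts.

\begin{obs}\label{o:elem}
\mbox{}
\begin{enumerate}[(i)]
\item Let $g\colon I\to I$ satisfy $g(p)=p$ and $g(x)>x$ for $x\in(p,r]$. If $p<p'\le r$, then $g^n([p,p'])\supset[p,r]$ for all large $n$.
\item Let $\alpha,\beta>1$ be real numbers with $\log\beta/\log\alpha$ irrational. If $\sigma_1<\sigma_2<\cdots$ are the numbers $\alpha^i\beta^j$ with $i,j\in\N_0$, then $\sigma_{k+1}/\sigma_k\to1$.
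\item Two periodic functions on $\R$ which agree on a half-line are equal.
\item Let $\Psi$ have period $t$ on $[a,b]$ and period $t'$ on $[a',b']$, where $a\le a'$ and $a'+t+t'\le b\le b'$. Then $\Psi$ has period $t$ on $[a,b']$.
\end{enumerate}
\end{obs}

\begin{proof}
(i) The intervals $g^n([p,p'])$ increase. Their union is invariant, so its supremum cannot belong to $(p,r]$.

(ii) For every $\varepsilon>0$, finitely many of the numbers $j\log\beta$ are $\varepsilon$-dense modulo $\log\alpha$. Hence the numbers $\log\sigma_k$ are $\varepsilon$-dense in a half-line.

(iii) A period of the first function is a period of the second on a half-line, and therefore on $\R$. So the two functions have a common period.

(iv) If $b<u+t\le b'$, then $u>a'$. Move the pair $u,u+t$ to the left by a multiple of $t'$ until its first point lies in $[a',a'+t']$. The values of $\Psi$ do not change, and both points now lie in $[a,b]$.
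\end{proof}

\subsection{Window perturbations and folding maps}
The regular $m$-fold window perturbation of \cite[Section 2.1]{BCOT} replaces the graph of a map over an interval by $m$ compressed copies of it, every second one reflected. When the window is all of $I$ no condition on the parity of $m$ is needed, and the perturbation of a map $\psi$ is $\psi T_m$. Thus a relation $f\psi=\psi\tau$ with a folding map $\tau$ says that $f\psi$ is a regular window perturbation of $\psi$ or of $x\mapsto\psi(1-x)$. Folding maps preserve $\lambda$, they are closed under composition, and those with at least two laps are ergodic. The function $F(u):=2\dist(u,\Z)$ satisfies
\begin{equation}\label{e:fold}
F(mu)=T_m(F(u)),\qquad F(mu+\tfrac12)=1-T_m(F(u)).
\end{equation}

\begin{obs}\label{o:fold}
Pairwise commuting folding maps have a common fixed point.
\end{obs}

\begin{proof}
A folding map with an odd number of laps fixes $1/2$. Suppose that one of the maps, say $\tau$, has an even number of laps, so that $\tau(0)=\tau(1)$. Every map $\tau'$ of the family sends $0$ into $\{0,1\}$. Hence $\tau'(\tau(0))=\tau(\tau'(0))=\tau(0)$.
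\end{proof}

\subsection{Results from the literature}
Besides the Schauder--Tychonoff fixed point theorem, the proof of Theorem~\ref{t:main} uses the following two statements.

\begin{thm}[Furstenberg {\cite[Part IV]{Fu}}]\label{t:furst}
Let $\alpha,\beta\ge2$ be integers with $\log\beta/\log\alpha$ irrational. Every proper closed subset of $\R/\Z$ which is invariant under multiplication by $\alpha$ and by $\beta$ is finite.
\end{thm}

An inverse limit of arcs is a chainable continuum. Chainable continua are tree-like, and their subcontinua are chainable. We regard a point as a chainable continuum.

\begin{thm}\label{t:cont}
Let $X$ be a chainable continuum.
\begin{enumerate}
\item {\rm(Hamilton \cite{Ha})} Every map $X\to X$ has a fixed point.
\item {\rm(Fugate and McLean \cite{FM}, for all tree-like continua)} The fixed point set of a homeomorphism of $X$ of finite order is a nonempty continuum.
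\end{enumerate}
\end{thm}

\section{Repelling fixed points and large intervals for commuting maps}\label{sec:sources}

In this section we assume (H). The aim is to find a fixed point of $h$ near which all elements of $S$ are monotone and from which the whole interval can be reached.

\begin{definition}
An interval $M=[q,r]$ with $q<r$ is a \emph{right window} at $q$ if $h(q)=q$, the map $h$ is strictly increasing on $M$, and $h(x)>x$ for $x\in(q,r]$. \emph{Left windows} are defined symmetrically. A \emph{source} is a point $q$ together with a side on which it has a window. The \emph{unstable set} of a source is $W:=\bigcup_{n\ge0}h^n(M)$, where $M$ is one of its windows. The source is \emph{full} if $W$ is dense in $I$. A full source is \emph{accessible} if there is an interval $A\subset(0,1)$ such that $h(A)$ contains one of its windows.
\end{definition}

The union defining $W$ is increasing, so $W$ is connected and $h(W)=W$. By Observation~\ref{o:elem}(i), $W$ does not depend on the window. A full source at a point of $(0,1)$ is accessible, since a small window can serve as $A$.

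Let $a:=\min\fix(h)$ and $b:=\max\fix(h)$, and call the components of $[a,b]\setminus\fix(h)$ \emph{gaps}. Since $h(x)>x$ for $x<a$ and $h(x)<x$ for $x>b$, every source points into a gap. Conversely, exactly one source points into a given gap $G$. Indeed, if $h(x)>x$ on $G$, then $h'\ge1$ at the left endpoint of $G$, so $h$ is strictly increasing near that point; the other case is symmetric. We denote the unstable set of this source by $W_G$. Observation~\ref{o:elem}(i) gives $G\subset W_G$.

Call a gap $G$ \emph{folded} if $h$ is not strictly increasing on $\overline G$. A folded gap contains a point where $h'\le0$ and, by the mean value theorem, a point where $h'=1$. Since $h'$ is uniformly continuous, \emph{there are only finitely many folded gaps}. If $G$ is not folded, then $h$ maps $\overline G$ homeomorphically onto itself and $\overline{W_G}=\overline G$.

\begin{lemma}\label{l:sources}
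Let $s\in S$ and consider a source with unstable set $W$. Then $s$ maps each of its sufficiently small windows homeomorphically onto a window of a source with unstable set $s(W)$. There are finitely many full sources, and this rule defines an action of $\Z^d$ on them in which $\be$ acts trivially.
\end{lemma}

\begin{proof}
Write $s^*s=h^k$ as in \eqref{e:divide}. On a small window $M$ the map $h^k$ is injective, so $s$ is strictly monotone on $M$. Let $M'$ be a smaller window with $h(M')\subset M$. On $s(M')$ we have $h=s\circ h\circ(s|M)^{-1}$. Hence $s(M')$ is a window, and its unstable set is $\bigcup_n h^ns(M')=s(W)$. Since $s$ is surjective, full sources go to full sources.

A full source points into a folded gap or into the gap $(0,1)$, so there are finitely many of them. The semigroup $S$ acts on them and $h$ acts trivially. By \eqref{e:divide} each element of $S$ acts as a permutation, which gives the action of $\Z^d$.
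\end{proof}

\begin{lemma}\label{l:exist}
Suppose that no interval other than $I$ is $S$-invariant. Then $h$ has an accessible full source.
\end{lemma}

\begin{proof}
Note that the hypothesis excludes common fixed points. Let $\mathcal J$ be the family of intervals $J$ with $h(J)=J$. The semigroup $S$ acts on $\mathcal J$ by taking images. By \eqref{e:divide} each $s\in S$ acts as a permutation, whose inverse is induced by $s^*$. These permutations fix $I$, and they preserve inclusions and nonempty intersections. We will use that if $S$ permutes a subfamily of $\mathcal J$, then the intersection of that subfamily is $S$-invariant.

\smallskip
\noindent\textbf{Step 1. The interval $I$ is not a finite union of members of $\mathcal J\setminus\{I\}$.}
Suppose that it is. The union of two intersecting members of $\mathcal J$ belongs to $\mathcal J$, so a cover of the least possible size has two members. Call $J\in\mathcal J\setminus\{I\}$ a \emph{half} if $J\cup K=I$ for some $K\in\mathcal J\setminus\{I\}$. A half contains exactly one of the points $0,1$, and we call it left or right accordingly. Two halves are nested if and only if they are on the same side. Since $S$ permutes the halves, each $s\in S$ either preserves both sides or exchanges them.

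If no element exchanges the sides, then the intersection of all left halves is a proper $S$-invariant interval, a contradiction. So let $t\in S$ exchange the sides, and put
$$\mathcal E:=\{J: J\text{ is a half and } J\cap t(J)\ne\emptyset\}.$$
By commutativity $S$ permutes $\mathcal E$.

The family $\mathcal E$ is nonempty. To see this, take halves $J,K$ with $J\cup K=I$, so that $J\cap K\neq\emptyset$, and write $K=t(J')$ with $J'$ a half. Then $J$ and $J'$ are on the same side, and the larger of the two belongs to $\mathcal E$.

Any two members $J,K$ of $\mathcal E$ intersect. This is clear if they are on the same side. Otherwise $K=t(J')$ with $J'\in\mathcal E$ on the same side as $J$. If $J''$ is the smaller of $J$ and $J'$, then $J\cap K\supset J''\cap t(J'')\ne\emptyset$.

Pairwise intersecting compact intervals have a common point. Hence $\bigcap\mathcal E$ is a proper $S$-invariant interval, again a contradiction.

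\smallskip
\noindent\textbf{Step 2. There is a full source.}
The set $U:=\fix(h)\cup\bigcup_G W_G$ contains $[a,b]$ and is connected. It is $S$-invariant by Lemma~\ref{l:sources}, so $\overline U=I$. Removing the folded gaps from $[a,b]$ leaves finitely many intervals, and $h$ maps each of them bijectively onto itself. These intervals and the sets $\overline{W_G}$ with $G$ folded form a finite cover of $I$ by members of $\mathcal J$. By Step~1 one of them equals $I$.

If it is an interval of the first kind, then $h$ is a homeomorphism, and so is each $f_i$. Then either all $f_i$ are increasing and fix $0$, or some $f_i$ is decreasing and its unique fixed point is fixed by all of $S$. Both are impossible. Therefore $\overline{W_G}=I$ for some gap $G$.

\smallskip
\noindent\textbf{Step 3. Accessibility.}
We are done if some full source lies at a point of $(0,1)$, so suppose that none does. The set of points carrying full sources is $S$-invariant, so it is not a singleton. Thus both $0$ and $1$ carry full sources. Let $[0,r]$ be a window and let $0<\delta<r$. The interval $[\delta,1]$ contains a window of the full source at $1$, so it is not $h$-invariant. Hence $h(x)<\delta$ for some $x\ge\delta$, and necessarily $x>r$. Letting $\delta\to0$ we find $x_0\ge r$ with $h(x_0)=0$. Since $h(1)=1$, we have $x_0\in(0,1)$. Symmetrically, $h(x_1)=1$ for some $x_1\in(0,1)$. The interval $A$ with endpoints $x_0,x_1$ satisfies $h(A)=I$.
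\end{proof}

Next we collapse the parts of $I$ which do not expand. Call an interval $J$ \emph{large} if $h^n(J)\to I$. Write $x\sim y$ if the interval with endpoints $x,y$ is not large.

\begin{lemma}\label{l:large}
Suppose that $h$ has an accessible full source, and let $M$ be one of its windows.
\begin{enumerate}
\item An interval $J$ is large if and only if some $h^n(J)$ contains a window of this source. In that case $h^n(J)\supset M$ for all large $n$.
\item Every interval sufficiently close to a large interval is large.
\item The relation $\sim$ is a closed equivalence relation whose classes are proper subintervals of $I$. Each $s\in S$ maps classes into classes.
\end{enumerate}
\end{lemma}

\begin{proof}
The windows of a full source are large. Conversely, let $J$ be large and let $A$ be as in the definition of accessibility. Then some $h^n(J)$ contains $A$ in its interior. So $h^{n+1}(J')$ contains a window for $J'=J$ and for all $J'$ close to $J$. Together with Observation~\ref{o:elem}(i) this proves (1) and (2).

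If the union of two intervals contains a window of our source, then one of them contains a smaller window. By (1), the union of two intersecting intervals which are not large is therefore not large. Subintervals of intervals which are not large are not large either. So $\sim$ is an equivalence relation with connected classes. It is closed by (2), and its classes are proper because $I$ is large.

Finally, suppose that $s(J)$ is large, and write $s^*s=h^k$. Then $h^{n+k}(J)=s^*(h^ns(J))\to s^*(I)=I$, so $J$ is large. Hence $x\sim y$ implies $s(x)\sim s(y)$.
\end{proof}

In this situation $I/{\sim}$ is an arc, and we identify it with $I$. We obtain a nondecreasing surjection $\pi\colon I\to I$ whose fibers are the classes, and commuting surjections $\bar f_i\colon I\to I$ with $\bar f_i\pi=\pi f_i$.

\section{Change of measure and a normal form for commuting maps}\label{sec:measure}

The main result of this section is the following proposition.

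\begin{proposition}\label{p:dich}
Assume {\rm(H)} and suppose that $h$ has an accessible full source. Then at least one of the following holds:
\begin{enumerate}[(A)]
\item there is a subgroup $\Delta\subset\Z^d$ of rank $d-1$ such that $\bar f^{\ba}=\bar f^{\bb}$ whenever $\ba,\bb\in\N_0^d$ and $\ba-\bb\in\Delta$,
\item there are pairwise commuting folding maps $\tau_1,\dots,\tau_d$ and a continuous surjection $\psi\colon I\to I$ with $\bar f_i\psi=\psi\tau_i$ for all $i$.
\end{enumerate}
\end{proposition}

We fix an accessible full source. After reflecting $I$ if necessary, it has a right window $M=[q,r]$.

\subsection{The unstable ray and its measure}
The branch of $h^{-1}$ with values in $M$ is defined on $M$, is increasing, and moves every point of $(q,r]$ towards $q$. So it is conjugate to $x\mapsto x/2$ on $[0,1]$, by an increasing homeomorphism $\Phi\colon[0,1]\to M$. The formula $\Phi(2^nx):=h^n(\Phi(x))$ extends $\Phi$ to a map
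$$\Phi\colon[0,\infty)\to I\quad\text{with}\quad\Phi(2x)=h(\Phi(x)).$$
Its image is the unstable set of the source, which is dense.

Let $\Gamma\subset\Z^d$ be the stabilizer of the source and let $\Gamma^+:=\Gamma\cap\N_0^d$. By Lemma~\ref{l:sources}, $\Gamma$ has finite index and contains $\be$. Adding multiples of $\be$ to a basis, we see that the group $\Gamma$ is generated by finitely many elements of $\Gamma^+$.

Let $\ba\in\Gamma^+$. By Lemma~\ref{l:sources} the map $(\Phi|[0,1])^{-1}f^{\ba}\Phi$ is defined and strictly increasing near $0$. It fixes $0$ and commutes with $x\mapsto2x$ near $0$. Therefore its germ extends uniquely to a homeomorphism $\phi_{\ba}$ of $[0,\infty)$ which commutes with $x\mapsto2x$. Applying powers of $h$ we get
\begin{equation}\label{e:lift}
\Phi\circ\phi_{\ba}=f^{\ba}\circ\Phi\quad\text{on }[0,\infty),\qquad\ba\in\Gamma^+.
\end{equation}
Uniqueness gives $\phi_{\ba+\bb}=\phi_{\ba}\phi_{\bb}$ and $\phi_{\be}(x)=2x$. Thus $\ba\mapsto\phi_{\ba}$ extends to an action of $\Gamma$ on $[0,\infty)$.

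For intervals $K,L\subset[0,\infty)$ we say that $K$ \emph{covers} $L$ if $\Phi$ is injective on $L$ and $\Phi(K)\supset\Phi(L)$. By $L^\circ$ we denote the interior of $L$ relative to $[0,\infty)$.

\begin{lemma}\label{l:measure}
There are a nonzero Radon measure $\mu$ on $[0,\infty)$ and a homomorphism $\chi$ from $\Gamma$ to the multiplicative group $(0,\infty)$ such that:
\begin{enumerate}
\item $\mu(\phi_{\ba}(B))=\chi(\ba)\mu(B)$ for all $\ba\in\Gamma$ and all Borel sets $B$,
\item $\mu(L^\circ)\le\mu(K)$ whenever $K$ covers $L$,
\item $\mu((x,y))>0$ whenever $\Phi([x,y])$ is large,
\item $\chi(\be)>1$ and $\mu(\{0\})=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\noindent\textbf{Step 1. Variation.}
Let $\ell:=\max|h'|\ge1$. We have $\Var(\Phi|[0,2^n])=\Var(h^n|M)\le\ell^n$. So there is a nonzero nonatomic Radon measure $\nu$ with $\nu(K)=\Var(\Phi|K)$ for all intervals $K$. If $K$ covers $L$ and $\ba\in\Gamma^+$, then by \eqref{e:lift}
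\begin{equation}\label{e:var}
\nu(\phi_{\ba}(L))=\Var(f^{\ba}\Phi|L)=\Var(f^{\ba}|\Phi(L))\le\Var(f^{\ba}\Phi|K)=\nu(\phi_{\ba}(K)).
\end{equation}
The inequality holds because, by the intermediate value theorem, each finite increasing sequence in $\Phi(K)$ is the image of a monotone sequence in $K$.

\smallskip
\noindent\textbf{Step 2. A cone of measures.}
Let $\mathcal C$ be the convex cone of all Radon measures $\mu$ on $[0,\infty)$ such that
\begin{align}
\mu(2B)&\le2\ell\,\mu(B)&&\text{for all Borel sets }B,\label{e:c1}\\
\mu(\phi_{\ba}(L^\circ))&\le\mu(\phi_{\ba}(K))&&\text{whenever $\ba\in\Gamma^+$ and $K$ covers $L$.}\label{e:c2}
\end{align}
By Step~1 it contains the nonzero measure $B\mapsto\sum_{n\ge0}(2\ell)^{-n}\nu(2^nB)$.

The cone is closed in the vague topology. Indeed, \eqref{e:c1} can be tested on nonnegative continuous functions with compact support. In \eqref{e:c2} the left side is lower semicontinuous in $\mu$, and the right side is upper semicontinuous.

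Fix a continuous function $\omega\ge0$ with compact support which equals $1$ on $[0,1]$. By \eqref{e:c1}, every $\mu\in\mathcal C$ satisfies $\mu([0,2^n])\le(2\ell)^n\int\omega\,d\mu$. Hence $\int\omega\,d\mu>0$ for all nonzero $\mu\in\mathcal C$, and the convex set $\mathcal B:=\{\mu\in\mathcal C:\int\omega\,d\mu=1\}$ is vaguely compact.

\smallskip
\noindent\textbf{Step 3. A common eigenvector.}
For $\ba\in\Gamma^+$ put $(P_{\ba}\mu)(B):=\mu(\phi_{\ba}(B))$. These operators are linear, injective and vaguely continuous. They commute and they preserve $\mathcal C$.

Let $\mathcal C'\ne\{0\}$ be a closed convex subcone of $\mathcal C$ preserved by all of them, and let $\ba\in\Gamma^+$. By the Schauder--Tychonoff theorem, the map $\mu\mapsto P_{\ba}\mu/\int\omega\,dP_{\ba}\mu$ has a fixed point in $\mathcal B\cap\mathcal C'$. So for some $c>0$ the set $\{\mu\in\mathcal C':P_{\ba}\mu=c\mu\}$ is again a nonzero closed convex subcone preserved by all the operators. We start with $\mathcal C$ and repeat this for finitely many elements of $\Gamma^+$ which generate $\Gamma$. The result is a nonzero $\mu\in\mathcal C$ satisfying (1). Property (2) is \eqref{e:c2} with $\ba=0$.

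\smallskip
\noindent\textbf{Step 4. Positivity.}
Since $\mu([0,2^n))=\chi(\be)^n\mu([0,1))$ and $\mu\neq0$, we have $\mu([0,1))>0$. Suppose that $\Phi([x,y])$ is large. By Lemma~\ref{l:large} there are an interval $K\subset(x,y)$ and $n\in\N$ with $\Phi(2^nK)=h^n(\Phi(K))\supset M$. Then $2^nK$ covers $[0,1]$, so $\chi(\be)^n\mu(K)\ge\mu([0,1))>0$. This proves (3).

In particular $\mu((0,1))>0$. The numbers $\mu((0,2^{-n}))=\chi(\be)^{-n}\mu((0,1))$ tend to $0$, so $\chi(\be)>1$. Now (1) with $B=\{0\}$ gives $\mu(\{0\})=0$.
\end{proof}

Our new coordinate is the distribution function $\theta(x):=\mu([0,x])$. By Lemma~\ref{l:measure} it is positive on $(0,\infty)$ and unbounded, and
\begin{equation}\label{e:theta}
\theta(\phi_{\ba}(x))=\chi(\ba)\theta(x),\qquad\qquad
\theta(x)=\theta(y)\ \Longrightarrow\ \pi\Phi(x)=\pi\Phi(y).
\end{equation}

\subsection{Interval factors of two circle endomorphisms}
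The coordinate $\theta$ controls only the maps $f^{\ba}$ with $\ba\in\Gamma^+$. The next lemma, which involves no smoothness, will let us reach the remaining ones.

\begin{lemma}\label{l:circle}
Let $\alpha,\beta\ge2$ be integers with $\log\beta/\log\alpha$ irrational, and let $\Psi\colon\R\to I$ be a continuous surjection with least period $1$. Suppose that maps $g_1,g_2\colon I\to I$ satisfy $g_1\Psi(u)=\Psi(\alpha u)$ and $g_2\Psi(u)=\Psi(\beta u)$ for all $u$.
\begin{enumerate}
\item If a continuous surjection $s\colon I\to I$ commutes with $g_1$ and $g_2$, then there are $m\in\Z\setminus\{0\}$ and $c\in\R$ with $s\Psi(u)=\Psi(mu+c)$ for all $u$.
\item There is $c\in\R$ with $\Psi(u)=\Psi(c-u)$ for all $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s$ be as in (1). The point $w:=s\Psi(0)$ is fixed by $g_1$ and $g_2$. So $Z:=\Psi^{-1}(w)/\Z$ is a proper closed subset of $\R/\Z$ invariant under multiplication by $\alpha$ and $\beta$. By Theorem~\ref{t:furst} it is finite. Choose $k\in\N$ such that multiplication by $\alpha^k$ and multiplication by $\beta^k$ are both idempotent on $Z$. Then all elements of $\Sigma:=\{\alpha^{ki}\beta^{kj}:i,j\ge1\}$ induce the same map of $Z$.

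Suppose that we are given $z\in\Psi^{-1}(w)$ and vectors $(u_n,v_n)\to(0,0)$ with
\begin{equation}\label{e:near}
u_n>0\quad\text{and}\quad s\Psi(u_n)=\Psi(z+v_n).
\end{equation}
Let $\rho_n$ be the length of $(u_n,v_n)$. After passing to a subsequence, $(u_n,v_n)/\rho_n$ converges to a unit vector $(\xi,\eta)$ with $\xi\ge0$. Choose $c\in\R$ with $\sigma z\equiv c\pmod 1$ for all $\sigma\in\Sigma$. Applying $g_1$ and $g_2$ repeatedly to \eqref{e:near} gives
$$s\Psi(\sigma u_n)=\Psi(c+\sigma v_n),\qquad\sigma\in\Sigma.$$
Given $t>0$, Observation~\ref{o:elem}(ii) provides elements $\sigma(n)\in\Sigma$ with $\sigma(n)\rho_n\to t$. Hence $s\Psi(t\xi)=\Psi(c+t\eta)$ for all $t>0$.

Both $s\Psi$ and $\Psi$ are periodic and nonconstant, so $\xi\neq0$ and $\eta\ne0$. With $m:=\eta/\xi$, Observation~\ref{o:elem}(iii) gives $s\Psi(u)=\Psi(mu+c)$ on $\R$. Replacing $u$ by $u+1$ shows that $|m|$ is a period of $\Psi$, so $m\in\Z$.

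To prove (1) it remains to arrange \eqref{e:near}. Take any $u_n\downarrow0$ and choose $z_n\in[0,1]$ with $\Psi(z_n)=s\Psi(u_n)$. Pass to a subsequence with $z_n\to z$, and put $v_n:=z_n-z$.

To prove (2) take $s=\id$ and let $z$ be the least positive point of $\Psi^{-1}(w)$. The function $\Psi-w$ vanishes at $0$ and at $z$ and has constant sign between them. By the intermediate value theorem we can satisfy \eqref{e:near} with $v_n<0$. Then $\Psi(u)=\Psi(mu+c)$ with $m<0$, and comparing least periods gives $m=-1$.
\end{proof}

\subsection{Proof of the normal form}

\begin{proof}[Proof of Proposition~\ref{p:dich}]
The group $\chi(\Gamma)$ is finitely generated and torsion free, and it contains $\alpha:=\chi(\be)>1$.

Suppose first that it is cyclic. Then $\Delta:=\ker\chi$ has rank $d-1$. If $\ba,\bb\in\Gamma^+$ and $\ba-\bb\in\Delta$, then \eqref{e:lift} and \eqref{e:theta} give
$$\bar f^{\ba}\pi\Phi=\pi\Phi\phi_{\ba}=\pi\Phi\phi_{\bb}=\bar f^{\bb}\pi\Phi.$$
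Since $\pi\Phi$ has dense image, $\bar f^{\ba}=\bar f^{\bb}$. For arbitrary $\ba,\bb\in\N_0^d$ with $\ba-\bb\in\Delta$, choose $\bc\in\N_0^d$ such that $\ba+\bc$ is a multiple of $\be$. Then $\ba+\bc,\bb+\bc\in\Gamma^+$, so $\bar f^{\ba}\bar f^{\bc}=\bar f^{\bb}\bar f^{\bc}$. As $\bar f^{\bc}$ is surjective, (A) holds.

From now on suppose that $\chi(\Gamma)$ is not cyclic. Then it is dense in $(0,\infty)$, and there is $\bb\in\Gamma$ such that $\beta:=\chi(\bb)$ has $\log\beta/\log\alpha$ irrational. After adding a multiple of $\be$ we may assume that $\bb\in\Gamma^+$ and $\beta>1$. We will prove (B).

\smallskip
\noindent\textbf{Step 1. Linearization.}
The measure $\mu$ has no atoms. Indeed, suppose that $x>0$ is an atom, and choose $\ba_n\in\Gamma$ such that the numbers $\chi(\ba_n)$ are distinct and lie in $(\frac12,1)$. By \eqref{e:theta} the points $\phi_{\ba_n}(x)$ belong to $[0,x]$. They are distinct because their masses are distinct, and each has mass at least $\frac12\mu(\{x\})$. This contradicts $\mu([0,x])<\infty$.

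So $\theta$ is a continuous nondecreasing surjection of $[0,\infty)$. By \eqref{e:theta} there is a continuous $\Psi_0\colon[0,\infty)\to I$ with $\Psi_0\theta=\pi\Phi$, and by \eqref{e:lift}
\begin{equation}\label{e:lin}
\bar f^{\ba}\Psi_0(u)=\Psi_0(\chi(\ba)u),\qquad\ba\in\Gamma^+,\ u\ge0.
\end{equation}

\smallskip
\noindent\textbf{Step 2. One piece of the graph is repeated.}
We claim that there are $0<u_0<u_1$ and $c>0$ such that
\begin{equation}\label{e:transl}
\Psi_0(u+c)=\Psi_0(u)\quad\text{for }u\in[u_0,u_1].
\end{equation}
By Lemma~\ref{l:large}, each window of our source contains a large interval in its interior. So there are disjoint large intervals $J_1,J_2,J_3\subset(q,r)$, listed from left to right. Choose $n\in\N$, $x_1\in J_1$ and $x_2\in J_2$ with $h^n(x_1)=q$ and $h^n(x_2)=r$. Let $p$ be the largest fixed point of $h^n$ in $[x_1,x_2]$. Then $p<x_2$ and $h^n(x)>x$ on $(p,x_2]$, so $(h^n)'(p)\ge1$. Hence $h^n$ is strictly increasing on some interval $N=[p,p']$ with $p<p'<x_2$, and $h^n(N)\supset N$. By Observation~\ref{o:elem}(i) some iterate of $N$ under $h^n$ contains $[p,x_2]$. The next one contains $[p,r]\supset J_3$, so $N$ is large.

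Let $L=[y,y']\subset(0,1)$ be the interval with $\Phi(L)=N$. Let $y''\in(y,y')$ satisfy $h^n\Phi(y'')=p'$, and put $L':=[2^ny,2^ny'']$. Then $\Phi$ maps each of $L$ and $L'$ onto $N$ by an increasing homeomorphism. If $x\in L$ and $x'\in L'$ have the same image, then the intervals $[y,x]$ and $[2^ny,x']$ cover one another. By Lemma~\ref{l:measure}(2) and Step~1 they have equal measure. Therefore
$$\theta(x')=\theta(x)+c,\quad\text{where } c:=(\alpha^n-1)\theta(y)>0.$$
This proves \eqref{e:transl} with $[u_0,u_1]:=\theta(L)$. This interval is nondegenerate by Lemma~\ref{l:measure}(3).

\smallskip
\noindent\textbf{Step 3. The graph is eventually periodic.}
Let $\sigma_1<\sigma_2<\cdots$ be as in Observation~\ref{o:elem}(ii). By \eqref{e:lin} and \eqref{e:transl}, $\Psi_0(u+\sigma_kc)=\Psi_0(u)$ for $u\in[\sigma_ku_0,\sigma_ku_1]$. For large $k$ put
$$V_k:=[\sigma_{k+1}u_0,\sigma_ku_1],\qquad t_k:=(\sigma_{k+1}-\sigma_k)c.$$
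If $u,u+t_k\in V_k$, then
$$\Psi_0(u)=\Psi_0(u+\sigma_{k+1}c)=\Psi_0((u+t_k)+\sigma_kc)=\Psi_0(u+t_k).$$
Thus $\Psi_0$ has period $t_k$ on $V_k$. Since $\sigma_{k+1}/\sigma_k\to1$, there is $k_0$ such that for all $k\ge k_0$ the interval $V_k\cap V_{k+1}$ has length at least $\frac12\sigma_k(u_1-u_0)$, while $t_k$ and $t_{k+1}$ are at most $\frac14\sigma_k(u_1-u_0)$. In particular this length is at least $t_{k_0}+t_{k+1}$. By Observation~\ref{o:elem}(iv) and induction, $\Psi_0$ has period $t_{k_0}$ on the half-line $\bigcup_{k\ge k_0}V_k$.

Let $\Psi\colon\R\to I$ be the periodic function which agrees with $\Psi_0$ on this half-line. It is surjective, because its image is compact and $\Psi_0(\alpha^j[u_0,u_1])=\pi(h^j(N))\to I$. Multiplying $\mu$ by a constant, we may assume that the least period of $\Psi$ is $1$. By \eqref{e:lin} and Observation~\ref{o:elem}(iii),
$$\bar f^{\ba}\Psi(u)=\Psi(\chi(\ba)u),\qquad\ba\in\Gamma^+,\ u\in\R.$$
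It follows that $\chi(\ba)$ is a period of $\Psi$ for each $\ba\in\Gamma^+$. In particular $\alpha$ and $\beta$ are integers.

\smallskip
\noindent\textbf{Step 4. Regular windows.}
We apply Lemma~\ref{l:circle} with $g_1=\bar f^{\be}$ and $g_2=\bar f^{\bb}$, using part (1) for each $s=\bar f_i$. By part (2), a translate $\widetilde\Psi$ of $\Psi$ is an even function. So there are $m_i\in\N$ and $c_i\in\R$ with
$$\bar f_i\widetilde\Psi(u)=\widetilde\Psi(m_iu+c_i),\qquad i=1,\dots,d,$$
where evenness allowed us to take $m_i$ positive. The left side is even in $u$, so $\widetilde\Psi(m_iu+c_i)=\widetilde\Psi(m_iu-c_i)$ for all $u$. Hence $2c_i\in\Z$. Similarly, $\bar f_i\bar f_j=\bar f_j\bar f_i$ yields
$$m_ic_j+c_i\equiv m_jc_i+c_j\pmod 1.$$
Thus the maps $u\mapsto m_iu+c_i$ commute on $\R/\Z$. By \eqref{e:fold} they project under $F$ to commuting folding maps $\tau_i$. Being even and of period $1$, the function $\widetilde\Psi$ equals $\psi F$ for a continuous surjection $\psi\colon I\to I$. Then $\bar f_i\psi=\psi\tau_i$ for all $i$, which is (B).
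\end{proof}

\section{Common fixed points and common invariant measures}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{t:main}]
(1) By compactness and Zorn's lemma there is a minimal $S$-invariant interval. We must show that it is a point, so suppose that it is not. Restricting the maps and rescaling affinely, we may assume that it is $I$. Each $f_i(I)$ is an $S$-invariant interval, so (H) holds with $\be=(1,\dots,1)$. By Lemma~\ref{l:exist} we can apply Proposition~\ref{p:dich}.

It suffices to find a common fixed point $w$ of $\bar f_1,\dots,\bar f_d$. Indeed, $\pi^{-1}(w)$ is then a proper $S$-invariant interval, which contradicts minimality. In case (B) we take the image under $\psi$ of the point given by Observation~\ref{o:fold}.

In case (A) consider the chainable continuum
$$X:=\{(x_n)_{n\ge0}\in I^{\N_0}:\bar f^{\be}(x_{n+1})=x_n\text{ for all }n\}.$$
The maps $\bar f_i$ act on $X$ coordinatewise. They commute and their composition is the shift homeomorphism, so each of them is a homeomorphism of $X$. We obtain an action of $\Z^d$ on $X$ in which $\Delta$ acts trivially. Since $\Delta$ has rank $d-1$, the group $\Z^d/\Delta$ is generated by one element $\gamma_0$ together with elements $\gamma_1,\dots,\gamma_k$ of finite order.

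Put $X_0:=X$, and for $j=1,\dots,k$ let $X_j$ be the set of fixed points of $\gamma_j$ in $X_{j-1}$. By commutativity each $X_j$ is invariant under the whole group. By Theorem~\ref{t:cont}(2) and induction it is a nonempty chainable continuum. By Theorem~\ref{t:cont}(1), $\gamma_0$ fixes a point of $X_k$. Any coordinate of this point can serve as $w$.

(2) By (1) the compact sets $\fix(f)$, with $f$ in the family, have the finite intersection property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ritt}]
Since $fg=gf$ is mixing, $f$ and $g$ are surjective. Mixing also provides $n\in\N$ and points $0<x<y<1$ with $(fg)^n(x)<x$ and $(fg)^n(y)>y$. Thus (H) holds with $\be=(n,n)$, and the largest fixed point of $h=(fg)^n$ in $[x,y]$ has a right window. Every nondegenerate interval is large. So this source is full and accessible, and we may take $\pi=\id$.

Case (B) of Proposition~\ref{p:dich} is statement (2). In case (A) take a nonzero vector in $\Delta$. If its entries were both positive or both negative, then $f^ag^b=\id$ for some $a,b\in\N$. Then $fg$ would be a homeomorphism of $I$, which cannot be mixing. Hence the vector is $\pm(a,-b)$ with $a,b\ge0$, and (1) holds.

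For the last assertion it suffices to find a nonatomic probability measure $\kappa$ with full support which is preserved by $f$ and $g$. As in \cite{BCOT}, the homeomorphism $x\mapsto\kappa([0,x])$ is then the required conjugacy.

In case (1) put $k:=a+b$, so that $f^k=(fg)^b$. A mixing interval map has dense periodic points, and an interval map with dense periodic points preserves a nonatomic probability measure with full support (see the Remark in the introduction of \cite{BCOT}). Let $\kappa_0$ be such a measure for $fg$. The measures $f^j_*\kappa_0$ are nonatomic, because $g^j_*f^j_*\kappa_0=\kappa_0$. The average $\kappa:=\frac1k\sum_{j=0}^{k-1}f^j_*\kappa_0$ is preserved by $f$ and by $fg$, hence also by $g$.

In case (2) put $\kappa:=\psi_*\lambda$. It has full support and is preserved by both maps. The folding map $\tau\tau'$ has at least two laps, since otherwise $(fg)^2=\id$. An atom $w$ of $\kappa$ would be periodic for $fg$. Then $\psi^{-1}(w)$ would be a closed set of positive measure, invariant under an iterate of $\tau\tau'$. By ergodicity it would equal $I$, which is impossible because $\psi$ is surjective.
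\end{proof}

\begin{remark}
Smoothness was used in three ways: there are finitely many folded gaps, $h$ and its iterates are monotone near their one-sided repelling fixed points, and the variation of $h^n$ grows at most exponentially. Only the last property holds for all Lipschitz maps. Our argument does not decide whether two commuting maps have a common fixed point when both are merely differentiable, or when one is $C^1$ and the other is merely continuous.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AM} A. Anu\v si\'c, C. Mouron, \emph{Strongly commuting interval maps}, Fund. Math. 257 (2022); arXiv:2010.15328.

\bibitem{Ba} G. Baxter, \emph{On fixed points of the composite of commuting functions}, Proc. Amer. Math. Soc. 15 (1964), 851--855.

\bibitem{BCOT} J. Bobok, J. \v Cin\v c, P. Oprocha, S. Troubetzkoy, \emph{Periodic points and shadowing property for generic Lebesgue measure preserving interval maps}, arXiv preprint, March 2021.

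\bibitem{Bo} W. M. Boyce, \emph{Commuting functions with no common fixed point}, Trans. Amer. Math. Soc. 137 (1969), 77--92.

\bibitem{Br} R. F. Brown, \emph{A good question won't go away: an example of mathematical research}, Amer. Math. Monthly 128 (2021), 62--68.

\bibitem{Ca} J. Cano, \emph{Common fixed points for a class of commuting mappings on an interval}, Proc. Amer. Math. Soc. 86 (1982), 336--338.

\bibitem{Co} H. Cohen, \emph{On fixed points of commuting functions}, Proc. Amer. Math. Soc. 15 (1964), 293--296.

\bibitem{Er} A. Eremenko, \emph{On some functional equations connected with iteration of rational functions}, Leningrad Math. J. 1 (1990), 905--919.

\bibitem{Fo} J. H. Folkman, \emph{On functions that commute with full functions}, Proc. Amer. Math. Soc. 17 (1966), 383--386.

\bibitem{FHP} J. Franks, M. Handel, K. Parwani, \emph{Fixed points of abelian actions on $S^2$}, Ergodic Theory Dynam. Systems 27 (2007), 1557--1581.

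\bibitem{FM} J. B. Fugate, T. B. McLean, \emph{Compact groups of homeomorphisms on tree-like continua}, Trans. Amer. Math. Soc. 267 (1981), 609--620.

\bibitem{Fu} H. Furstenberg, \emph{Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation}, Math. Systems Theory 1 (1967), 1--49.

\bibitem{Ha} O. H. Hamilton, \emph{A fixed point theorem for pseudo-arcs and certain other metric continua}, Proc. Amer. Math. Soc. 2 (1951), 173--174.

\bibitem{Hu} J. P. Huneke, \emph{On common fixed points of commuting continuous functions on an interval}, Trans. Amer. Math. Soc. 139 (1969), 371--381.

\bibitem{Is} J. R. Isbell, \emph{Commuting mappings of trees}, Bull. Amer. Math. Soc. 63 (1957), 419.

\bibitem{Jo} J. T. Joichi, \emph{On functions that commute with full functions and common fixed points}, Nieuw Arch. Wisk. (3) 14 (1966), 247--251.

\bibitem{Ju} G. Julia, \emph{M\'emoire sur la permutabilit\'e des fractions rationnelles}, Ann. Sci. \'Ecole Norm. Sup. (3) 39 (1922), 131--215.

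\bibitem{Mc} E. L. McDowell, \emph{Coincidence values of commuting functions}, Topology Proc. 34 (2009), 365--384.

\bibitem{MT} J. Milnor, W. Thurston, \emph{On iterated maps of the interval}, Lecture Notes in Math. 1342, Springer, 1988, 465--563.

\bibitem{Pa} W. Parry, \emph{Symbolic dynamics and transformations of the unit interval}, Trans. Amer. Math. Soc. 122 (1966), 368--378.

\bibitem{Ri} J. F. Ritt, \emph{Permutable rational functions}, Trans. Amer. Math. Soc. 25 (1923), 399--448.

\bibitem{Sc} A. J. Schwartz, \emph{Common periodic points of commuting functions}, Michigan Math. J. 12 (1965), 353--355.

\bibitem{Sh} A. L. Shields, \emph{On fixed points of commuting analytic functions}, Proc. Amer. Math. Soc. 15 (1964), 703--706.

\end{thebibliography}

\end{document}
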